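\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cost}{\mathfrak c}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\dd}{\,{\rm d}}

\begin{document}
\title[Waring's problem in function fields]{The asymptotic formula in Waring's problem in function fields: almost linearly many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11P55, 11T55, 11L15}
\keywords{Waring's problem, Weyl sums, function fields, polynomial method}

\begin{abstract}
Let $\Fq$ be a finite field of characteristic $p$, and let $k>p$ be coprime to $p$. We prove the expected asymptotic formula for the number of representations of an element of $\Fq[t]$ as a sum of $s$ $k$-th powers whenever
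\[
s\ge k\exp\bigl(C\sqrt{(\log k)\log (p\log k)}\,\bigr),
\]
where $C$ is an absolute constant. Thus $k^{1+o(1)}$ variables suffice over every fixed finite field. The exponent $1$ is best possible, and the bounds previously known for general $k$ were quadratic. We also obtain the sharp estimate for the $s$-th moment of the associated Weyl sum in the same range.
\end{abstract}

\maketitle

\section{Introduction}
The first great application of Weyl's work on equidistribution was to Waring's problem. Hardy and Littlewood used Weyl sums to obtain an asymptotic formula for the number of ways of writing a large integer as a sum of $s$ $k$-th powers. The formula is expected to hold with a number of variables linear in $k$. Even the sharp form of Vinogradov's mean value theorem, however, delivers it only with $k^2-k+O(\sqrt k)$ variables (see \cite{Bou2017, Woo2019}). The same quadratic barrier has been met in the polynomial ring over a fixed finite field. In this paper we show that in that setting $k^{1+o(1)}$ variables are enough.

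Some notation is needed to state the results. Let $\Fq$ be the field with $q=p^m$ elements, where $p$ is prime. Put $\mathbb K=\Fq(t)$ and $\mathbb K_\infty=\Fq((1/t))$. For $\alpha=\sum_ia_it^i\in\mathbb K_\infty$, let $\ord\alpha$ be the largest $i$ with $a_i\ne0$, and put $e(\alpha)=\exp(2\pi{\rm i}\,{\rm tr}(a_{-1})/p)$, where ${\rm tr}$ is the trace to $\mathbb F_p$. We give $\mathbb T=\{\alpha:\ord\alpha<0\}$ its Haar probability measure, and write $\{\alpha\}\in\mathbb T$ for the fractional part of $\alpha$. The Weyl sum of interest is
\[
f(\alpha)=\sum_{x\in\mathbb G_N}e(\alpha x^k),\qquad\text{where}\quad \mathbb G_N=\{x\in\Fq[t]:\ord x<N\}.
\]
A sum of $pk$-th powers is the $p$-th power of a sum of $k$-th powers, so nothing is lost by supposing that $p\nmid k$.

We formulate Waring's problem as in \cite{LW2010, Yam2016}. Let $\mathbb J_q^k[t]$ be the set of sums of $k$-th powers in $\Fq[t]$. For non-zero $n\in\mathbb J_q^k[t]$ put $P=\lceil(\ord n)/k\rceil$, with one exception: if $k\mid\ord n$ and the leading coefficient of $n$ is not a sum of $k$-th powers in $\Fq$, put $P=(\ord n)/k+1$. Let $R_{s,k}(n)$ count the solutions of
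\begin{equation}\label{1.1}
x_1^k+\ldots+x_s^k=n
\end{equation}
with $\ord x_i\le P$. The expected formula is
\begin{equation}\label{1.2}
R_{s,k}(n)=\mathfrak S_{s,k}(n)J_\infty(n)q^{(s-k)P}+o\bigl(q^{(s-k)P}\bigr).
\end{equation}
Here $J_\infty(n)$ is the number of non-zero $\mathbf c\in\Fq^s$ for which $c_1^k+\ldots+c_s^k$ is the coefficient of $t^{kP}$ in $n$, and
\[
\mathfrak S_{s,k}(n)=\sum_{g\ \text{monic}}\ \sum_{\substack{a\bmod g\\ (a,g)=1}}\Bigl(q^{-\ord g}\sum_{x\bmod g}e(ax^k/g)\Bigr)^se(-na/g).
\]
Let $\widetilde G_q(k)$ be the least integer such that \eqref{1.2} holds for all $s\ge\widetilde G_q(k)$.

Kubota \cite{Kub1974} proved that $\widetilde G_q(k)\le2^k+1$ when $k<p$. Using the Vinogradov-type estimates of \cite{KLZ2014}, Yamagishi \cite{Yam2016} treated all $k$ coprime to $p$. His bound is $2(1-1/p)k^2+O(k)$ when $k>p$ and $p\nmid k-1$. It is smaller for certain special exponents, and is $4k+5$ when $k=p^b+1$. When $p$ and $q$ are large in terms of $k$, Sawin \cite{Saw2024} obtained linear bounds by cohomological methods, and Hase-Liu \cite{Has2026} has reached $s>2k$ for $p>(k-1)^2$ and large $q$. For any one field $\Fq$, these geometric results cover only finitely many exponents. Our main theorem covers all the large ones.

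\begin{theorem}\label{theorem1.1}
There is an absolute constant $C$ with the following property. Suppose that $k>p$ and $p\nmid k$, and that
\begin{equation}\label{1.3}
s\ge k\exp\bigl(C\sqrt{(\log k)\log(p\log k)}\,\bigr).
\end{equation}
Then there exists $\delta>0$ such that, for all non-zero $n\in\mathbb J_q^k[t]$, one has
\[
R_{s,k}(n)=\mathfrak S_{s,k}(n)J_\infty(n)q^{(s-k)P}+O\bigl(q^{(s-k-\delta)P}\bigr),
\]
with $1\ll\mathfrak S_{s,k}(n)J_\infty(n)\ll1$. In particular, for each fixed $q$ one has $\widetilde G_q(k)\le k^{1+o(1)}$ as $k\to\infty$ through integers coprime to $p$.
\end{theorem}

There is a corresponding form of Hua's lemma.

\begin{theorem}\label{theorem1.2}
Under the hypotheses of Theorem \ref{theorem1.1}, one has
\[
\int_{\mathbb T}|f(\alpha)|^s\dd\alpha\ll q^{(s-k)N}.
\]
\end{theorem}

In neither theorem can the exponent $1$ of $k$ be lowered. When $s<k$ there are too few choices of the $x_i$ to represent every admissible $n$. Theorem \ref{theorem1.2} fails for $2\le s<2k$, since the integral is at least $q^{sN/2}$. We do not obtain a linear bound, and \eqref{1.3} improves on \cite{Yam2016} only when $k$ exceeds a fixed power of $p$.

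If one asks merely for the existence of a representation, then the variables may be confined to sets with multiplicative structure. In this way Liu and Wooley \cite{LW2010} showed that $O(k\log k)$ summands suffice in $\Fq[t]$, and Chow and Dietmann \cite{CD2026} have recently shown that $O(k)$ suffice in $\mathbb Z$. Such methods do not count all the representations. In another direction, the equidistribution theory of L\^e, Liu and Wooley \cite{LLW2025}, and of Champagne, Ge, L\^e, Liu and Wooley \cite[Theorem 4.3]{CGLLW2025}, describes those $\alpha$ with $|f(\alpha)|\ge q^{N-\eta}$ when $\eta/N$ is small in terms of $k$. Theorem \ref{theorem1.2} shows, for every $\eta\ge0$ and every $s$ satisfying \eqref{1.3}, that these $\alpha$ form a set of measure $O(q^{s\eta-kN})$.

Both theorems are deduced from an upper bound whose proof makes no use of exponential sums. Let $\rho_s(n;N)$ be the number of solutions of \eqref{1.1} with $x_i\in\mathbb G_N$.

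\begin{theorem}\label{theorem1.3}
Suppose that $k>p$ and $p\nmid k$, and put $h=\lfloor\log k/\log p\rfloor$. Let $r$ be a positive integer, let $0<\eta<1$, and suppose that
\begin{equation}\label{1.4}
s\ge4(h+1)p^{3r+2}(18p^3r)^{2+h/r}\,k\log(4pk/\eta).
\end{equation}
Then $\rho_s(n;N)\ll q^{(s-k+\eta)N}$, uniformly in $n\in\Fq[t]$.
\end{theorem}

We briefly describe the method. If $d$ is the sum of the base $p$ digits of $k$, then \eqref{1.1} amounts to about $mkN$ equations of degree only $d$ over $\mathbb F_p$. The number of solutions is at most the dimension of the quotient of a truncated polynomial ring by the leading forms of these equations. That dimension cannot decrease when the forms are degenerated by means of weights. One could try to degenerate each equation into a sum of monomials in variables of its own. But one such monomial may annihilate all but a proportion $1/k$ of the ring, and this leads back to $k^2$ summands. We therefore construct a degeneration in which a small set of variables is shared by many equations, which act on disjoint parts of the ring.

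Several ingredients have a history. The low degree of $x\mapsto x^k$ was exploited by Green \cite{Gre2017}. Lemma \ref{lemma3.1} is a form of the footprint bound \cite{GH2000}. Ranks of multiplication operators on filtered rings of functions are used to prove correlation bounds in complexity theory; see Smolensky \cite{Smo1993} and, for amplification over disjoint blocks of variables, \cite{CHLLTV2026, Cor2026}. Tensor products of Jordan blocks appear in the work of Han and Monsky \cite{HM1993} on Hilbert--Kunz functions, and degeneration by quadratic weights goes back to Strassen \cite{Str1987}. The new steps are Lemma \ref{lemma3.4} and the decomposition of the $k$-th power in \S4.

In \S2 we record the major arc estimate and two facts from linear algebra. Systems of forms in truncated polynomial rings are studied in \S3, and Theorem \ref{theorem1.3} is proved in \S4. We give a weak but explicit minor arc bound in \S5, and deduce Theorems \ref{theorem1.1} and \ref{theorem1.2} in \S6. Unless described as absolute, implicit constants may depend on $q,k,s,r$ and $\eta$, but not on $n$ or $N$.

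\section{Preliminaries}
From now on we suppose that $k>p$ and $p\nmid k$. We write
\[
k=\sum_{\nu\in E}k_\nu p^\nu\quad(1\le k_\nu\le p-1),\qquad d=\sum_{\nu\in E}k_\nu .
\]
Thus the least element of $E$ is $0$, the largest is $h\ge1$, and $d\ge2$.

Let $\mathfrak M$ be the set of $\alpha\in\mathbb T$ for which there exist $a,g\in\Fq[t]$ with
\[
g\ne0,\qquad\ord g\le N\qquad\text{and}\qquad\ord(g\alpha-a)<-(k-1)N,
\]
and put $\mathfrak m=\mathbb T\setminus\mathfrak M$. The contribution of these major arcs is known.

\begin{theorem}\label{theorem2.1}
Suppose that $s\ge2k+1$. There exists $\delta>0$ such that, for all non-zero $n\in\mathbb J_q^k[t]$ and with $N=P+1$, one has
\[
\int_{\mathfrak M}f(\alpha)^se(-n\alpha)\dd\alpha=\mathfrak S_{s,k}(n)J_\infty(n)q^{(s-k)P}+O\bigl(q^{(s-k-\delta)P}\bigr).
\]
Moreover, one has $1\ll\mathfrak S_{s,k}(n)J_\infty(n)\ll1$.
\end{theorem}

\begin{proof}
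See Yamagishi \cite[Theorem 2.1]{Yam2016}, which rests on \cite{Kub1974} and \cite[\S5]{LW2010}.
\end{proof}

All of our degenerations are justified by the next lemma.

\begin{lemma}\label{lemma2.2}
Let $V$ be a vector space with finite basis $\Omega$, and let $\Phi:\Omega\to\mathbb R$. For $j\in J$, let $T_j$ be an endomorphism of $V$ and let $W_j\in\mathbb R$. Suppose that, for each $\omega\in\Omega$, the vector $T_j\omega$ involves only basis elements $\omega'$ with $\Phi(\omega')\ge\Phi(\omega)+W_j$. Define $T_j'\omega$ by retaining the terms for which equality holds. Then
\[
\dim\sum_{j\in J}T_jV\ge\dim\sum_{j\in J}T_j'V.
\]
\end{lemma}

\begin{proof}
Grade $V$ by $\Phi$. Choose a basis of $\sum T_j'V$ among the vectors $T_j'\omega$. Each chosen vector is the lowest homogeneous component of the corresponding $T_j\omega$. A non-trivial linear relation among these $T_j\omega$ would yield, in the lowest degree involved, a non-trivial relation among the chosen vectors. The $T_j\omega$ in question are therefore linearly independent.
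\end{proof}

Next we show that a long sum of square-zero elements has cokernel of relative dimension close to $1/p$. Put $\gamma=\cos(\pi/p)$, with the convention that $\gamma^0=1$ also when $p=2$. Note that $1-\gamma\ge p^{-2}$.

\begin{lemma}\label{lemma2.3}
For each integer $a\ge0$, one has
\[
\dim\Fq[z_1,\ldots,z_a]/(z_1^2,\ldots,z_a^2,z_1+\ldots+z_a)\le2^a(p^{-1}+\gamma^a).
\]
\end{lemma}

\begin{proof}
Let $V_l=\Fq[T]/(T^l)$, and let $T$ act on tensor products as $T\otimes1+1\otimes T$. We must bound the number of Jordan blocks in $V_2^{\otimes a}$. On $V_l\otimes V_2=\Fq[y,z]/(y^l,z^2)$, the operator $T=y+z$ has cokernel of dimension at most $2$, and satisfies $T^l=ly^{l-1}z$ and $T^{l+1}=0$. Hence
\[
V_l\otimes V_2\cong V_{l-1}\oplus V_{l+1}\quad(1\le l<p),\qquad V_p\otimes V_2\cong V_p\oplus V_p.
\]
Give the block $V_l$ the mass $\sin(\pi l/p)/\sin(\pi/p)$. Tensoring with $V_2$ multiplies the total mass by $2\gamma$, so that $V_2^{\otimes a}$ has mass $(2\gamma)^a$. Every block with $1\le l<p$ has mass at least $1$, and there are at most $2^a/p$ blocks of size $p$. The lemma follows.
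\end{proof}

\section{Truncated polynomial rings}
Given a finite set $Z$ of variables, put $A(Z)=\Fq[Z]/(z^p:z\in Z)$. This ring has a basis consisting of the $p^{|Z|}$ monomials with all exponents less than $p$. By a {\it system} we mean a finite family $\mathbf g=(g_j)_{j\in J}$ of forms in $\Fq[Z]$ of a common positive degree. We put
\[
\Delta(\mathbf g)=p^{-|Z|}\dim A(Z)/(g_j:j\in J).
\]
This quantity is unaffected by adjoining unused variables, and does not decrease when forms are discarded. It is multiplicative over subsystems in disjoint sets of variables. For $I\subseteq J$ we write $\mathbf g_I=(g_j)_{j\in I}$. Finally, we denote by $s\mathbf g$ the system
\[
\bigl(g_j(Z_1)+\ldots+g_j(Z_s)\bigr)_{j\in J},
\]
where $Z_1,\ldots,Z_s$ are disjoint copies of $Z$.

The system attached to Waring's problem is $\mathbf y=(y_{j,\mu})$, in the variables $z_{b,\mu}$ with $0\le b<N$ and $\mu\in\mathbb Z/m\mathbb Z$. It consists of the forms of degree $d$ defined by
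\begin{equation}\label{3.1}
\sum_jy_{j,\mu}t^j=\prod_{\nu\in E}\Bigl(\sum_{0\le b<N}z_{b,\mu+\nu}\,t^{bp^\nu}\Bigr)^{k_\nu}.
\end{equation}

\begin{lemma}\label{lemma3.1}
For all $n\in\Fq[t]$, one has $\rho_s(n;N)\le q^{sN}\Delta(s\mathbf y)$.
\end{lemma}

\begin{proof}
With $x=\sum_bx_bt^b\in\mathbb G_N$ we associate the point given by $z_{b,\mu}=x_b^{p^\mu}$. At this point $z_{b,\mu}^p=z_{b,\mu+1}$, and $y_{j,\mu}$ is the $p^\mu$-th power of the coefficient of $t^j$ in $x^k$. The solutions of \eqref{1.1} are thus identified with a set $\mathcal S\subseteq\Fq^{smN}$. On $\mathcal S$, each form of $s\mathbf y$ is constant, and the $p$-th power of each variable is equal to a variable.

Let $\mathcal I$ be the homogeneous ideal generated by the forms of $s\mathbf y$ and the $p$-th powers of the variables. Choose monomials forming a basis modulo $\mathcal I$; there are $q^{sN}\Delta(s\mathbf y)$ of them. Every form is a linear combination of these monomials plus a form in $\mathcal I$ of the same degree, and the latter agrees on $\mathcal S$ with a polynomial of smaller degree. By induction on the degree, the chosen monomials span the space of all functions $\mathcal S\to\Fq$. This space has dimension $\rho_s(n;N)$.
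\end{proof}

We now measure how many copies of a system are needed before each equation saves a factor of nearly $p$. Fix a number $\varepsilon$ with $0<\varepsilon<1$.

\begin{definition}\label{definition3.2}
The {\it cost} $\cost(\mathbf g)$ of a system $\mathbf g=(g_j)_{j\in J}$ is the least positive integer $s$ such that
\begin{equation}\label{3.2}
\Delta(s\mathbf g_I)\le p^{-(1-\varepsilon)|I|}\qquad\text{for all }I\subseteq J.
\end{equation}
If there is no such integer, the cost is infinite.
\end{definition}

A subsystem of $\mathbf g$ plainly has cost at most $\cost(\mathbf g)$. Suppose next that the variables are given real weights, and that every monomial of $g_j$ has weight at least $W_j$. If $g_j'$ is the part of $g_j$ of weight exactly $W_j$, we call $\mathbf g'=(g_j')$ a {\it degeneration} of $\mathbf g$. Lemma \ref{lemma2.2}, applied to multiplication by the $g_j$, shows that $\Delta(\mathbf g)\le\Delta(\mathbf g')$. Setting some variables equal to zero is a degeneration, as one sees by giving them weight $1$, giving the others weight $0$, and taking $W_j=0$. In particular, the bound \eqref{3.2} holds for every $s\ge\cost(\mathbf g)$.

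\begin{lemma}\label{lemma3.3}
Let $\mathbf g=(g_j)_{j\in J}$ be a system, and let $(J_\tau)$ be a partition of $J$.
\begin{itemize}
\item[(a)] If $\mathbf g'$ is a degeneration of $\mathbf g$, then $\cost(\mathbf g)\le\cost(\mathbf g')$.
\item[(b)] If the systems $\mathbf g_{J_\tau}$ involve pairwise disjoint sets of variables, then $\cost(\mathbf g)\le\max_\tau\cost(\mathbf g_{J_\tau})$.
\item[(c)] Suppose that each variable is given a grade in a Euclidean space, and that each $g_j$ is homogeneous of grade $D_j$. Suppose that there are points $C_\tau$ with $|D_j-C_\tau|<|D_j-C_\sigma|$ whenever $j\in J_\tau$ and $\sigma\ne\tau$. Then
\[
\cost(\mathbf g)\le\sum_\tau\cost(\mathbf g_{J_\tau}).
\]
In particular, this holds for the partition of $J$ according to the value of $D_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $s\mathbf g_I'$ is a degeneration of $s\mathbf g_I$, and part (b) follows from multiplicativity.

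For part (c), let $d'$ be the degree of the forms. We may suppose that the costs $s_\tau=\cost(\mathbf g_{J_\tau})$ are finite, and we put $s=\sum s_\tau$. Allot $s_\tau$ of the $s$ copies of the variables to $\tau$. In such a copy, give a variable of grade $D$ the weight $|C_\tau|^2/d'-2C_\tau\cdot D$. Every monomial of $g_j$ in this copy then has weight $|D_j-C_\tau|^2-|D_j|^2$. When $j\in J_\tau$, this weight is least precisely in the copies allotted to $\tau$. Hence $s\mathbf g_I$ degenerates to the union of the systems $s_\tau\mathbf g_{I\cap J_\tau}$, taken in disjoint variables, and \eqref{3.2} follows.
\end{proof}

The next lemma is the source of our saving. It deals with as many as $L^{F+1}$ equations, in only about $(F+1)Lr$ variables, at a cost not much greater than $L^{F+1}$.

\begin{lemma}\label{lemma3.4}
Let $L=p^r$. For $0\le i\le F$, let $u_{i,\lambda}$ $(\lambda\in\Lambda_i)$ be at most $L$ non-constant monomials of a common degree. Suppose that each involves at most $r+1$ variables, with exponents less than $p$, and that no variable occurs in two of the $u_{i,\lambda}$. Then the system
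\[
g_{\boldsymbol\lambda}=u_{0,\lambda_0}u_{1,\lambda_1}\cdots u_{F,\lambda_F}\qquad(\boldsymbol\lambda\in\Lambda_0\times\ldots\times\Lambda_F)
\]
has cost at most $p^2(2p^2L)^{F+1}\log(2p/\varepsilon)$.
\end{lemma}

\begin{proof}
By adjoining unused variables, we may suppose that $Z$ is the disjoint union of sets $Z_{i,\lambda}$ of exactly $r+2$ variables, with $u_{i,\lambda}\in\Fq[Z_{i,\lambda}]$. A basis monomial $\omega$ of $A(Z)$ is a product of factors $\omega_{i,\lambda}$ in these sets of variables, and each factor has $p^2L$ possible values. Say that $(i,\lambda)$ is {\it live} for $\omega$ when $\omega_{i,\lambda}\in\{1,u_{i,\lambda}\}$. We simplify the operator of multiplication by $g_{\boldsymbol\lambda}$ in two steps.

First, let $\Phi_1(\omega)$ be the total degree of the factors $\omega_{i,\lambda}$ that are not live. When $\omega g_{\boldsymbol\lambda}\ne0$ in $A(Z)$, one has $\Phi_1(\omega g_{\boldsymbol\lambda})\ge\Phi_1(\omega)$, with equality if and only if $\omega_{i,\lambda_i}=1$ for every $i$. We retain only these transitions. They do not alter the set of live pairs.

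Second, call $\omega$ {\it regular} if it has exactly one live pair $(i,\lambda_i)$ for each $i$, and then call $\boldsymbol\lambda$ its {\it colour}. Put $\Phi_2(\omega)=0$ for regular $\omega$, and $\Phi_2(\omega)=\deg\omega$ otherwise. The remaining transitions preserve $\Phi_2$ on regular monomials and increase it on all others. We retain only the former, and denote the resulting operator by $T_{\boldsymbol\lambda}$. Thus $T_{\boldsymbol\lambda}\omega=\omega g_{\boldsymbol\lambda}$ when $\omega$ is regular of colour $\boldsymbol\lambda$ and all its live factors are $1$. In all other cases $T_{\boldsymbol\lambda}\omega=0$.

The pairs $\{\omega,T_{\boldsymbol\lambda}\omega\}$ with $T_{\boldsymbol\lambda}\omega\ne0$ are pairwise disjoint, even as $\boldsymbol\lambda$ varies. Those of a given colour occupy a proportion $\theta$ of the basis, independent of the colour, where
\begin{equation}\label{3.3}
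\theta\ge2\Bigl(\frac1{p^2L}\Bigl(1-\frac2{p^2L}\Bigr)^{L-1}\Bigr)^{F+1}\ge2(2p^2L)^{-F-1}.
\end{equation}

Now fix a set $I$ of colours. Let $T^{(s)}_{\boldsymbol\lambda}$ be the operator on $A(Z)^{\otimes s}$ obtained by summing the actions of $T_{\boldsymbol\lambda}$ on the $s$ factors. We apply Lemma \ref{lemma2.2} twice, with all $W_j=0$, using first $\Phi_1$ and then $\Phi_2$, each summed over the factors. This shows that $\Delta(s\mathbf g_I)$ is at most the relative codimension of the sum of the images of the $T^{(s)}_{\boldsymbol\lambda}$ with $\boldsymbol\lambda\in I$.

The space $A(Z)$ is the direct sum of the planes spanned by our pairs and of lines on which every $T_{\boldsymbol\lambda}$ vanishes. This gives a decomposition of $A(Z)^{\otimes s}$ into invariant summands. Consider a summand with $a_{\boldsymbol\lambda}$ tensor factors that are planes of colour $\boldsymbol\lambda$. Operators of different colours act on different tensor factors, so by Lemma \ref{lemma2.3} the relative codimension in this summand is at most $\prod_{\boldsymbol\lambda\in I}(p^{-1}+\gamma^{a_{\boldsymbol\lambda}})$.

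We average over the summands, weighted by dimension. This amounts to choosing $s$ basis monomials independently and uniformly at random. On expanding the product, we obtain
\[
\Delta(s\mathbf g_I)\le\sum_{I'\subseteq I}p^{-|I\setminus I'|}\bigl(1-(1-\gamma)\theta|I'|\bigr)^s\le\bigl(p^{-1}+\exp(-\theta s/p^2)\bigr)^{|I|}.
\]
Take $s=\lfloor p^2(2p^2L)^{F+1}\log(2p/\varepsilon)\rfloor$. Then \eqref{3.3} gives $\exp(-\theta s/p^2)\le\varepsilon/(2p)$. Since $1+\varepsilon/2\le p^\varepsilon$, we arrive at \eqref{3.2}.
\end{proof}

\section{The coefficients of a $k$-th power}
In this section we cut the system $\mathbf y$ into pieces of the shape treated in Lemma \ref{lemma3.4}. There are three reductions, which we present from the innermost outwards.

Fix a positive integer $r$, and put $L=p^r$. We group the digits of $k$ according to the value of $L^{\lceil\nu/r\rceil}$. Let $1=U_0<U_1<\ldots<U_F$ be the values taken by this quantity for $\nu\in E$, and let $E_0,\ldots,E_F$ be the corresponding subsets of $E$. Put
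\[
d_i=\sum_{\nu\in E_i}k_\nu,\qquad M=\sum_{i=0}^Fd_iU_i,\qquad Q_i=U_i/U_{i-1}\quad(1\le i\le F).
\]
When $\nu\in E_i$, the ratio $U_i/p^\nu$ is an integer between $1$ and $L$. Moreover,
\begin{equation}\label{4.1}
|E_i|\le r,\quad d_i\le pr,\quad F\le1+h/r,\quad U_F\le kL,\quad M\ge k,\quad L\mid Q_i.
\end{equation}
We abbreviate
\[
\Gamma=kp^2L^2(18p^3r)^{2+h/r}\log(2p/\varepsilon).
\]

In our first model of the $k$-th power, each digit has its own variables, and all digits in one group advance in the same unit. Given a positive integer $B$, define forms $w_j$ in the variables $\xi_{\nu,\beta}$ by
\begin{equation}\label{4.2}
\sum_jw_jt^j=\prod_{i=0}^F\prod_{\nu\in E_i}\Bigl(\sum_{\beta=0}^B\xi_{\nu,\beta}\,t^{\beta U_i}\Bigr)^{k_\nu}.
\end{equation}

\begin{lemma}\label{lemma4.1}
There is a positive integer $K$, independent of $B$, such that the system $(w_j)_{K\le j\le MB-K}$ has cost at most $\Gamma$.
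\end{lemma}

\begin{proof}
A monomial of $w_j$ is specified by choosing $k_\nu$ labels $\beta\in[0,B]$ for each $\nu\in E$, subject to the condition $\sum U\beta=j$. Here the sum is over all $d$ labels, and $U=U_i$ for a label belonging to the group $E_i$. Since $k_\nu<p$, every such monomial occurs with a non-zero coefficient.

We begin by selecting one monomial from each $w_j$. Consider the choices of labels in $\mathbb Z$ that minimise $\sum U\beta^2$ subject to $\sum U\beta=j$. The constraint can be met because $U_0=1$. In a minimiser, two labels from the same group differ by at most $1$, since otherwise they could be moved towards each other. Next, let $\beta$ belong to $E_{i-1}$ and $\beta'$ to $E_i$. Replacing these labels by $\beta\mp Q_i$ and $\beta'\pm1$ preserves the constraint, and changes $\sum U\beta^2$ by $U_i(Q_i+1\pm2(\beta'-\beta))$. In a minimiser, therefore,
\begin{equation}\label{4.3}
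|\beta-\beta'|\le Q_i.
\end{equation}
It follows that all the labels lie within some distance $K_1=K_1(p,k,r)\in\mathbb Z^+$ of their weighted mean $j/M$. Put $K=MK_1$. When $K\le j\le MB-K$, every minimiser has its labels in $[0,B]$.

Give $\xi_{\nu,\beta}$, for $\nu\in E_i$, the weight $U_i\beta^2+\vartheta_{\nu,\beta}$. Here the numbers $\vartheta_{\nu,\beta}$ lie in $(0,1/d)$ and, together with $1$, are linearly independent over $\mathbb Q$. Then $w_j$ has a unique lightest monomial $\mathfrak u_j$, and its labels form a minimiser. By Lemma \ref{lemma3.3}(a), it is enough to bound the cost of the system $(\mathfrak u_j)$.

We next describe these monomials. The labels of $\mathfrak u_j$ in the group $E_i$ consist of $d_i-\kappa_i$ copies of some integer $\beta_i$ and $\kappa_i$ copies of $\beta_i+1$, where $0\le\kappa_i<d_i$. The corresponding factor of $\mathfrak u_j$ is the lightest way of distributing these labels among the digits in $E_i$. It therefore depends only on $(i,\beta_i,\kappa_i)$. At most one digit receives both labels. For if $\nu$ and $\nu'$ both did so, then multiplication by
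\[
\frac{\xi_{\nu,\beta_i+1}\,\xi_{\nu',\beta_i}}{\xi_{\nu,\beta_i}\,\xi_{\nu',\beta_i+1}}
\]
or by its inverse would produce a lighter monomial. Hence the factor involves at most $r+1$ variables, and its exponents are less than $p$.

We now split the system twice by means of Lemma \ref{lemma3.3}(c). First, for $\nu\in E_i$, let the grade of $\xi_{\nu,\beta}$ be the standard basis vector of $\mathbb R^{3(F+1)}$ indexed by $(i,\beta\bmod3)$. The grade of $\mathfrak u_j$ determines, and is determined by, the pairs $(\beta_i\bmod3,\kappa_i)$. There are thus at most $(3pr)^{F+1}$ classes. Within one class we may write
\[
\mathfrak u_j=u_{0,\beta_0}u_{1,\beta_1}\cdots u_{F,\beta_F}.
\]
Distinct factors $u_{i,\beta}$ occurring in the class have no variable in common, because for each $i$ the values of $\beta$ are congruent modulo $3$.

Fix such a class, and put $l_i=\lfloor\beta_i/L\rfloor$. Let $\mathbf e_1,\ldots,\mathbf e_F$ be the standard basis of $\mathbb R^F$, and put $\mathbf e_0=\mathbf e_{F+1}=\mathbf 0$. Give every variable of $u_{i,\beta}$ the grade $d_i^{-1}\lfloor\beta/L\rfloor(\mathbf e_{i+1}-\mathbf e_i)$. Then $\mathfrak u_j$ has grade $(l_{i-1}-l_i)_{1\le i\le F}$. By \eqref{4.1} and \eqref{4.3} we have $|l_{i-1}-l_i|\le Q_i/L$, so the number of subclasses is at most
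\[
\prod_{i=1}^F(2Q_i/L+1)\le3^FU_FL^{-F}.
\]

Within one subclass, monomials with different values of $l_0$ have different values of every $l_i$, and so share no variable. For a given value of $l_0$, each $\beta_i$ takes at most $L$ values. Since distinct $j$ give distinct monomials $\mathfrak u_j$, the monomials with a given $l_0$ form a subsystem of a system as in Lemma \ref{lemma3.4}. By Lemma \ref{lemma3.3}(b), the bound of that lemma applies to the whole subclass. The total cost is therefore at most
\[
(3pr)^{F+1}\cdot3^FU_FL^{-F}\cdot p^2(2p^2L)^{F+1}\log(2p/\varepsilon)\le p^2U_FL(18p^3r)^{F+1}\log(2p/\varepsilon).
\]
In view of \eqref{4.1}, this is at most $\Gamma$.
\end{proof}

In the second model the digits still have their own variables, but their true units $p^\nu$ are restored. Define forms $v_j$ in the variables $\zeta_{\nu,b}$ by
\begin{equation}\label{4.4}
\sum_jv_jt^j=\prod_{\nu\in E}\Bigl(\sum_{b=0}^{LB}\zeta_{\nu,b}\,t^{bp^\nu}\Bigr)^{k_\nu},
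\end{equation}
and let $J$ be the set of integers $j$ with $K\le j\le kLB-K$.

\begin{lemma}\label{lemma4.2}
When $B$ is even and sufficiently large, the system $(v_j)_{j\in J}$ has cost at most $2L\Gamma$.
\end{lemma}

\begin{proof}
Give $\zeta_{\nu,b}$ the grade $bp^\nu\in\mathbb R$, so that $v_j$ has grade $j$. We apply Lemma \ref{lemma3.3}(c) with
\[
J_\tau=J\cap[(\tau-1)kB/2,\ \tau kB/2),\qquad C_\tau=(\tau-\tfrac12)kB/2-\tfrac14\qquad(1\le\tau\le2L).
\]
It remains to show that each non-empty system $(v_j)_{j\in J_\tau}$ has cost at most $\Gamma$.

For each $i$ and each $\nu\in E_i$, choose an integer $b_\nu$ with $0\le b_\nu\le LB-BU_i/p^\nu$. Set all variables equal to zero except for those $\zeta_{\nu,b}$ with $b=b_\nu+\beta U_i/p^\nu$ and $0\le\beta\le B$. After renaming the variables, the product \eqref{4.4} becomes $t^S$ times the product \eqref{4.2}, where $S=\sum_\nu k_\nu p^\nu b_\nu$. By Lemma \ref{lemma4.1}, it is enough to arrange that
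\begin{equation}\label{4.5}
J_\tau\subseteq[S+K,\ S+MB-K].
\end{equation}
By raising the $b_\nu$ one unit at a time, we can take $S$ from $0$ to $kLB-MB$ in steps of size at most $k$. Choose the largest of these values with $S+K\le\min J_\tau$. If it is the final value, then \eqref{4.5} is clear. Otherwise
\[
S+MB-K>\min J_\tau+MB-2K-k.
\]
Since $M\ge k$, the right hand side exceeds $\min J_\tau+kB/2$ when $B$ is large, and again \eqref{4.5} holds.
\end{proof}

In the system $\mathbf y$, all the digits draw on the same variables. We separate them by means of a convex weight whose slopes are the powers of $p$.

\begin{proof}[Proof of Theorem \ref{theorem1.3}]
Take $\varepsilon=\eta/(2k)$. Fix $B$ as in Lemma \ref{lemma4.2}, put $\ell=LB+1$, and suppose that $B$ is so large that $|J|\ge(1-\varepsilon)k\ell$. Divide the integers into the blocks
\[
\mathcal B_a=\{a\ell,a\ell+1,\ldots,a\ell+LB\}\qquad(a\in\mathbb Z).
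\]
Let $\phi:\mathbb R\to\mathbb R$ be a continuous function having slope $p^a$ on $[a\ell-\frac12,(a+1)\ell-\frac12]$ for each $a$. As $\phi$ is convex, there are constants $c_a$ such that
\begin{equation}\label{4.6}
\phi(b)\ge p^ab+c_a\qquad(b\in\mathbb Z),
\end{equation}
with equality if and only if $b\in\mathcal B_a$. Give the variable $z_{b,\mu}$ the weight $\phi(b)$.

Put $A=\lfloor N/\ell\rfloor-h$, which we may suppose to be positive, and write
\[
j_a=\ell\sum_{\nu\in E}k_\nu(a+\nu)p^\nu=j_0+k\ell a.
\]
Let $\mathbf y^*$ be the subsystem of $\mathbf y$ formed by the $y_{j_a+j,\mu}$ with $0\le a<A$, $j\in J$ and $\mu\in\mathbb Z/m\mathbb Z$. These indices are distinct, so $\mathbf y^*$ has $mA|J|$ members.

Consider a term of $y_{j_a+j,\mu}$ in the expansion of \eqref{3.1}. To each factor arising from the digit $\nu$, apply \eqref{4.6} with $a+\nu$ in place of $a$. We find that the term has weight at least
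\[
p^a(j_a+j)+\sum_{\nu\in E}k_\nu c_{a+\nu}.
\]
Equality holds if and only if every factor arising from the digit $\nu$ has $b\in\mathcal B_{a+\nu}$. All of these blocks lie in $[0,N)$. Hence $\mathbf y^*$ has a degeneration in which $y_{j_a+j,\mu}$ is replaced by the form $v_j$ in the variables
\begin{equation}\label{4.7}
\zeta_{\nu,b}=z_{(a+\nu)\ell+b,\,\mu+\nu}\qquad(\nu\in E,\ 0\le b\le LB).
\end{equation}

We have obtained one copy of $(v_j)_{j\in J}$ for each pair $(a,\mu)$, but these copies may share variables. Put $\varpi=\exp(\pi{\rm i}/(h+1))$, and give $z_{b,\mu}$ the grade $\varpi^a\in\mathbb C$ when $b\in\mathcal B_a$. The copy indexed by $(a,\mu)$ has grade $\varpi^a\sum_\nu k_\nu\varpi^\nu$. The sum here has positive imaginary part, so the grade determines $a$ modulo $2h+2$. Distinct pairs $(a,\mu)$, with $a$ in a fixed class modulo $2h+2$, give disjoint sets of variables in \eqref{4.7}. Lemmata \ref{lemma3.3} and \ref{lemma4.2} therefore yield
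\[
\cost(\mathbf y^*)\le(2h+2)\cdot2L\Gamma,
\]
and this is the right hand side of \eqref{1.4}. For $s$ satisfying \eqref{1.4}, we conclude from Lemma \ref{lemma3.1} that
\[
\rho_s(n;N)\le q^{sN}\Delta(s\mathbf y^*)\le q^{sN-(1-\varepsilon)A|J|}\ll q^{sN-(1-2\varepsilon)kN}.
\]
Since $2\varepsilon k=\eta$, the theorem is proved.
\end{proof}

\section{A minor arc estimate}
The loss $q^{\eta N}$ in Theorem \ref{theorem1.3} is removed by a pointwise bound on the minor arcs. As \eqref{1.4} depends only logarithmically on $\eta$, a very weak bound will do, provided that its exponent is explicit. Estimates of this type are available in \cite{CGLLW2025, LLW2025, Yam2016}. For completeness, we give a short direct proof of one that suits our purpose.

\begin{lemma}\label{lemma5.1}
Put $\sigma=2^{-d-3}k^{-4}$. When $N\ge16k^5$ and $\alpha\in\mathfrak m$, one has $|f(\alpha)|<q^{(1-\sigma)N}$.
\end{lemma}

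\begin{proof}
Suppose that $\alpha\in\mathbb T$ and $|f(\alpha)|\ge q^{(1-\sigma)N}$. We show that $\alpha\in\mathfrak M$. Put $Y=\lfloor2^d\sigma N\rfloor+2k$ and $H=k^3Y$, and note that $4kH\le N$.

Write $k=P_1+\ldots+P_d$, where $P_1=1$ and the power $p^\nu$ occurs $k_\nu$ times. The $d$-fold difference of $x^k$ is the multi-additive form
\[
\Psi(x_1,\ldots,x_d)=\sum_{\pi\in S_d}x_{\pi(1)}^{P_1}\cdots x_{\pi(d)}^{P_d}.
\]
By Weyl differencing, the mean of $e(\alpha\Psi)$ over $\mathbb G_N^d$ is at least $q^{-2^d\sigma N}$. This mean is the probability that the character induced in any one variable is trivial. It therefore does not decrease when a variable is restricted to a subgroup.

Let $0\le l\le l_0$, where $l_0=N-3H-k$. We restrict to $x_i=t^lw_i^{p^h}$ with $w_i\in\mathbb G_Y$ for $i<d$, and to $x_d=t^ly$ with $y\in\mathbb G_{N-l}$. Then
\[
\Psi=t^{kl}\sum_{\nu\in E}(C_\nu(\mathbf w)y)^{p^\nu},
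\]
where $C_\nu\in\mathbb F_p[\mathbf w]$ is a form of degree $kp^{h-\nu}-p^h<k^2$. These degrees are distinct. Also $C_0\ne0$, since the coefficient of $x_1^{P_2}\cdots x_{d-1}^{P_d}x_d$ in $\Psi$ is $\prod k_\nu!$. Call $\mathbf w\in\mathbb G_Y^{d-1}$ {\it good} if
\begin{equation}\label{5.1}
e\Bigl(\alpha t^{kl}\sum_{\nu\in E}(C_\nu(\mathbf w)y)^{p^\nu}\Bigr)=1\qquad\text{for all }y\in\mathbb G_{N-l}.
\end{equation}
The proportion of good $\mathbf w$ is at least $q^{-2^d\sigma N}$, and this exceeds $k^2q^{-Y}$.

We claim that the $\mathbb K$-span of the vectors $\mathbf C(\mathbf w)=(C_\nu(\mathbf w))_{\nu\in E}$, with $\mathbf w$ good, contains the vector $(1,0,\ldots,0)$ supported at $\nu=0$. If not, some polynomial $\sum b_\nu C_\nu$, with $b_\nu\in\mathbb K$ and $b_0=1$, vanishes at every good $\mathbf w$. This polynomial is non-zero and of degree less than $k^2$, contrary to the Schwartz--Zippel lemma.

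By Cramer's rule there are consequently good tuples $\mathbf w_i$, and polynomials $\lambda_i$ and $g_l\ne0$ of order at most $|E|k^2Y\le H$, such that $\sum_i\lambda_i\mathbf C(\mathbf w_i)=(g_l,0,\ldots,0)$. Apply \eqref{5.1} to $\mathbf w_i$, with $\lambda_iy$ in place of $y$, and multiply over $i$. By the additivity of the Frobenius map, we obtain $e(\alpha t^{kl}g_ly)=1$ for all $y\in\mathbb G_{N-l-H}$. This means that $\ord\{\alpha t^{kl}g_l\}<-(N-l-H)$. Hence, for some $a_l\in\Fq[t]$, we have
\[
\alpha t^{kl}=a_l/g_l+\beta_l,\qquad\text{with}\quad\ord\beta_l<-2H-k.
\]

When $l<l_0$, the element $t^k\beta_l-\beta_{l+1}$ is rational with denominator $g_lg_{l+1}$, and has order less than $-2H$. It must therefore vanish. Thus $\beta_{l_0}=t^{kl_0}\beta_0$, and
\[
\ord(g_0\alpha-a_0)<H-kl_0\le-kN+4kH\le-(k-1)N.
\]
As $\ord g_0\le H\le N$, we have $\alpha\in\mathfrak M$.
\end{proof}

\section{The asymptotic formula}
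We first choose the parameters in Theorem \ref{theorem1.3}. Take $\eta=\sigma/2$, with $\sigma$ as in Lemma \ref{lemma5.1}, and take
\[
r=\Bigl\lceil\sqrt{h\log(ph)/\log p}\,\Bigr\rceil .
\]
Let $u$ be the least integer $s$ satisfying \eqref{1.4}, and note that $u\ge k$. Since $ph\le p^h\le k$, we have $r\le h$. With absolute implicit constants, it follows that
\[
\log(h+1)+r\log p+(2+h/r)\log(18p^3r)\ll\sqrt{h(\log p)\log(ph)}\ll\sqrt{(\log k)\log(p\log k)}.
\]
Moreover $d\le p(h+1)$, so that $\log(4pk/\eta)\ll p\log k$, again with an absolute constant. Thus, when the absolute constant $C$ is large enough, the hypothesis \eqref{1.3} implies that $s\ge4u+4$.

\begin{proof}[Proof of Theorem \ref{theorem1.1}]
We prove the conclusion for every $s\ge2u+1$. By orthogonality and Theorem \ref{theorem1.3},
\[
\int_{\mathbb T}|f(\alpha)|^{2u}\dd\alpha=\sum_n\rho_u(n;N)^2\le q^{uN}\max_n\rho_u(n;N)\ll q^{(2u-k+\sigma/2)N}.
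\]
Estimating the remaining $s-2u\ge1$ factors by Lemma \ref{lemma5.1}, we find that
\[
\int_{\mathfrak m}|f(\alpha)|^s\dd\alpha\ll q^{(s-k-\sigma/2)N}.
\]
When $N=P+1$, one has $R_{s,k}(n)=\int_{\mathbb T}f(\alpha)^se(-n\alpha)\dd\alpha$. The theorem now follows from Theorem \ref{theorem2.1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.2}]
Choose $v\in\{2u+1,2u+2\}$ with $p\nmid v$. Let $f_l(\alpha)$ be the sum of $e(\alpha x^k)$ over the monic polynomials $x$ of degree $l$. A sum $n$ of $v$ $k$-th powers of such polynomials has degree $kl$ and leading coefficient $v$, and hence has $P=l$. The preceding proof shows that $R_{v,k}(n)\ll q^{(v-k)l}$. By orthogonality, therefore,
\[
\int_{\mathbb T}|f_l(c\alpha)|^{2v}\dd\alpha\ll q^{(2v-k)l}\qquad(c\in\Fq^\times).
\]
Since
\[
f(\alpha)=1+\sum_{0\le l<N}\ \sum_{c\in\Fq^\times}f_l(c^k\alpha),
\]
Minkowski's inequality gives $\int_{\mathbb T}|f(\alpha)|^{2v}\dd\alpha\ll q^{(2v-k)N}$. The trivial bound $|f(\alpha)|\le q^N$ extends this estimate to all $s\ge2v$, and in particular to all $s\ge4u+4$.
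\end{proof}

\end{document}
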